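# A complete integrability criterion for rational, trigonometric and elliptic Calogero–Moser operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berest and Chalykh proved that the rational Calogero–Moser operator of a generalised locus configuration is completely integrable. We prove the converse, and extend both directions to trigonometric and elliptic potentials. Apart from one-dimensional direct summands, such an operator is completely integrable if and only if each singular hyperplane is either a mirror of the potential or satisfies the locus relations. As consequences we prove the conjecture of Chalykh, Etingof and Oblomkov that all generalised Lamé operators are algebraically integrable, and the integrability of all Sergeev–Veselov operators, including the exceptional and elliptic ones.

## 1. Introduction

Let $V=\mathbb C^n$, with the standard bilinear form and Laplacian $\Delta$. Let $F$ be the field of meromorphic functions on $V$. For a discrete subgroup $\Lambda\subset\mathbb C$ of rank $0$ or $1$ put $\wp_\Lambda(z)=\sum_{\lambda\in\Lambda}(z-\lambda)^{-2}$. In rank $2$ let $\wp_\Lambda$ be the Weierstrass function. We study
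$$L=\Delta-u,\qquad u=\sum_{\alpha\in\mathcal A}u_\alpha\big((\alpha,x)\big),\qquad u_\alpha(z)=\sum_j c_{\alpha j}\,\wp_{\Lambda_\alpha}(z-z_{\alpha j}).\tag{1}$$
Here $\mathcal A$ consists of pairwise non-proportional vectors with $(\alpha,\alpha)=1$. The sums are finite and nonempty, $c_{\alpha j}\ne0$, and for each $\alpha$ the $z_{\alpha j}$ are distinct modulo $\Lambda_\alpha$. All the $\Lambda_\alpha$ have the same rank $0$, $1$ or $2$; these are the *rational*, *trigonometric* and *elliptic* cases. We do not assume that $u$ is periodic.

We call $L$ *completely integrable* if there are commuting operators $L_1=L,L_2,\dots,L_n\in F[\partial]$ whose principal symbols are constant in $x$ and algebraically independent. This is the setting of [BC, Theorem 1.1]. Constancy excludes trivial examples: in the plane, every potential homogeneous of degree $-2$ separates in polar coordinates.

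Let $\mathcal H$ be the set of polar hyperplanes of $u$. For $H\in\mathcal H$ with normal $\alpha\in\mathcal A$, let $s_H$ be the orthogonal reflection in $H$. In orthonormal coordinates $(t,y)$ with $H=\{t=0\}$,
$$u=c_Ht^{-2}+v,\qquad v=\sum_{m\ge0}v_m(y)\,t^m .$$
Call $H$ *integral* if $c_H=k(k+1)$ for an integer $k>0$. Consider three conditions on $H$.

- **(M)** *Mirror:* $u\circ s_H=u$.
- **(Q)** *Locus relations:* $H$ is integral and $v_1=v_3=\dots=v_{2k-1}=0$.
- **(S)** *Splitting:* $\alpha$ is orthogonal to all other vectors of $\mathcal A$.

For integral $H$, (M) implies (Q).

### Previous results

*Rational case.* Berest and Chalykh [BC, Theorems 3.3 and 9.3] proved complete integrability, and constructed a shift operator, for *generalised locus configurations*. In these, $u$ is invariant under a finite Coxeter group whose mirrors belong to the configuration, and all other hyperplanes satisfy (Q). They leave open both the converse and the trigonometric case.

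*Trigonometric case.* Integrability is known for root systems [O], and when all hyperplanes satisfy (Q) [C]. Sergeev and Veselov [SV] conjectured it for their deformed root systems and proved it for the series $A(n,m)$ and $BC(n,m)$.

*Elliptic case.* Integrability is known for root systems [Ch, OS] and for particular deformations [CEO, Kh, T2]; see [HLNR] for difference operators of type $A(n,m)$. Chalykh, Etingof and Oblomkov [CEO, §2] call $L$ a *generalised Lamé operator* if $u$ is a potential of the form (1) on a power of an elliptic curve and all hyperplanes satisfy (Q). They conjectured that these operators are algebraically integrable, and proved this assuming a strong form of complete integrability. The case $n=1$ is due to Gesztesy and Weikard [GW].

*Necessary conditions.* Taniguchi showed that a constant principal symbol of an integral is invariant under the reflection in each non-integral hyperplane [T1]. For central rational arrangements in the plane, he showed that integrability forces $v_1=(c_H-2)v_3=0$ [T2]. Condition (Q) is also necessary for the existence of a Baker–Akhiezer function [CFV].

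### New results

**Theorem 1.** *For an operator (1), the following are equivalent.*

(a) *$L$ is completely integrable.*

(b) *$L$ commutes with $n$ operators in $F[\partial]$ whose principal symbols are constant and algebraically independent.*

(c) *Every $H\in\mathcal H$ satisfies (M), (Q) or (S).*

**Theorem 2.** *Suppose that every $H\in\mathcal H$ satisfies (M) or (Q). Let $W$ be the group generated by the linear parts of the $s_H$ with $H$ non-integral. Then $W$ is finite, and $L$ lies in a maximal commutative subalgebra $\mathcal C\subset F[\partial]$. Moreover:*

1. *The elements of $\mathcal C$ have constant $W$-invariant principal symbols. Their coefficients are holomorphic off $\mathcal H$ and invariant under all periods of $u$.*
2. *The elements of $\mathcal C$ of order at most $m$ form a space of dimension $\dfrac{m^n}{n!\,|W|}+O(m^{n-1})$.*
3. *$\mathcal C$ has rank $|W|$. That is, for every sufficiently large finitely generated subalgebra $\mathcal C'$ and generic $\lambda\in\operatorname{Spec}\mathcal C'$, the system $A\psi=\lambda(A)\psi$, $A\in\mathcal C'$, has holonomic rank $|W|$.*
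4. *In the rational and trigonometric cases, let $L_W$ be obtained from $L$ by deleting the terms with integral polar hyperplanes. Then $LJ=JL_W$ for some nonzero differential operator $J$.*

**Corollary A.** *A rational operator (1) whose hyperplanes all pass through the origin is completely integrable if and only if it is the operator of a generalised locus configuration.*

**Corollary B.** *Every generalised Lamé operator is algebraically integrable.*

**Corollary C.** *The trigonometric and elliptic Sergeev–Veselov operators of types $A(n,m)$, $BC(n,m)$, $AB(1,3)$, $G(1,2)$ and $D(2,1,\lambda)$ are completely integrable. So are the trigonometric and elliptic versions of the Gaiotto–Rapčák operators.*

The criterion reduces integrability to explicit equations; we do not classify their solutions.

**Method.** We construct a formal wave operator on a compact variety. It produces a pseudodifferential integral with any prescribed constant symbol. We then show that making such an integral of order at most $m$ differential imposes only $O(m^{n-1})$ linear conditions on about $m^n/(n!\,|W|)$ parameters.

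Dressing by a wave operator is classical in soliton theory. The pole-order argument in Lemma 3 follows [CEO, §3], and the iterated commutators in Lemma 5 follow [B, BC].

## 2. Symbols near one hyperplane

Let $K=\mathbb C(\xi_1,\dots,\xi_n)$, and let $K_j$ consist of its homogeneous elements of degree $j$. For a commutative $\mathbb C$-algebra $\mathcal F$ with commuting derivations $\partial_1,\dots,\partial_n$, let $\Psi(\mathcal F)$ be the ring of series
$$A=\sum_{j\le r}a_j,\quad a_j\in\mathcal F\otimes K_j,\qquad A\circ A'=\sum_\nu\frac1{\nu!}\,\partial_\xi^\nu A\cdot\partial_x^\nu A' .$$
Tensor products are algebraic. We omit $\circ$ between operators when no confusion can arise. Differential operators are the series whose components are polynomial in $\xi$. Put $D=\sum_i\xi_i\partial_{x_i}$. Then
$$\Delta\circ A-A\circ\Delta=2DA+\Delta_xA .$$

In this section $\mathcal F=B((t))$, where $B$ is a commutative $\mathbb C$-algebra with commuting derivations $\partial_{y_1},\dots,\partial_{y_{n-1}}$. Write $\xi=(\tau,\eta)$, so that $D=\tau\partial_t+D'$ with $D'=\sum\eta_i\partial_{y_i}$. Call a symbol or series *regular* if it contains no negative powers of $t$. Regular series form a subring. Looking at the highest pole shows:
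$$\text{if } a\in B((t))\otimes K\text{ is not regular, then } Da\text{ has a pole of order at least }2.\tag{2}$$

**Lemma 3.** *Let $w,w'$ be regular of order at most $0$, and write $(\Delta-w)\circ A-A\circ(\Delta-w')=\sum e_i$. If $e_i$ is regular for all $i>j$, then $a_i$ is regular for all $i\ge j$, and $e_j-2Da_{j-1}$ is regular.*

*Proof.* The difference $e_i-2Da_{i-1}$ is built from $w$, $w'$ and the $a_{i'}$ with $i'\ge i$. Use (2) and descending induction. ∎

Put $\ell_c=\partial_t^2-ct^{-2}$. There is a unique series $U_c=\sum_{j\ge0}\mu_j(t\tau)^{-j}$ with $\mu_j\in\mathbb C$, $\mu_0=1$ and $\ell_cU_c=U_c\partial_t^2$. Indeed, this equation reads $2(j+1)\mu_{j+1}=(j(j+1)-c)\mu_j$.

Given $c,c'\in\mathbb C$, write $\widetilde A=U_c^{-1}AU_{c'}$. This has the same order and principal symbol as $A$. For a function $f=\sum f_mt^m\in B((t))$, homogeneity gives
$$\widetilde f=\sum_{j\ge0}\tau^{-j}\sum_m\kappa_j(m)\,f_m\,t^{m-j},\qquad\kappa_0(m)=1,\tag{3}$$
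with constants $\kappa_j(m)$ depending on $c,c'$. Let $N(c,c')$ be the set of integers $m\ge0$ for which $\widetilde{t^m}$ is regular. By (3), $\widetilde f$ is regular if and only if all exponents occurring in $f$ lie in $N(c,c')$.

**Lemma 4.**

(i) *If $c=k(k+1)$ with $k\in\mathbb Z_{\ge0}$, then $N(c,c)=2\mathbb Z_{\ge0}\cup\mathbb Z_{\ge2k}$. For all other $c$, $N(c,c)=2\mathbb Z_{\ge0}$.*

(ii) *If $c'=c$ and $0\le m\notin N(c,c)$, then $\kappa_{m+1}(m)\ne0$.*

(iii) *$N(k(k+1),0)\supset\mathbb Z_{\ge k}$.*

*Proof.* Let $c'=c$. A direct computation gives
$$[\ell_c,[\ell_c,t^{m+2}]]=2(m+2)(m+1)(t^m\ell_c+\ell_ct^m)+m(m+2)(4c+1-m^2)\,t^{m-2}.$$
Conjugate this identity by $U_c$. For $m=0$ it becomes $[\Delta,[\Delta,\widetilde{t^2}]]=8\tau^2$. By Lemma 3, $\widetilde{t^2}$ is regular, and hence so are its powers.

For odd $m\ge1$, take the coefficient of $t^{-1}$, which vanishes on $t$-derivatives. We get
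$$4(m+1)\,\kappa_{m+1}(m)=-m(4c+1-m^2)\,\kappa_{m-1}(m-2).$$
Since $\kappa_0(-1)=1$, it follows that $\kappa_{m+1}(m)\ne0$ unless $c=k(k+1)$ for an integer $k\ge0$ with $2k+1\le m$. Nonvanishing of $\kappa_{m+1}(m)$ implies $m\notin N(c,c)$.

Now let $c=k(k+1)$. Put $\theta=t\partial_t$ and $\Pi=(\theta-1)(\theta-3)\cdots(\theta-2k+1)$. Evaluating on powers of $t$ shows that $\ell_c\,t^{-k}\Pi=t^{-k}\Pi\,\partial_t^2$. Hence $U_c=t^{-k}\,\Pi\,\partial_t^{-k}$.

We have $t^m=\theta(\theta-1)\cdots(\theta-m+1)\,\partial_t^{-m}$, so $\Pi^{-1}t^m$ is regular for $m\ge2k$. Therefore
$$U_c^{-1}t^mU_c=\partial_t^k\,\Pi^{-1}t^m\,\Pi\,\partial_t^{-k}\qquad\text{and}\qquad U_c^{-1}t^m=\partial_t^k\,\Pi^{-1}t^{k+m}$$
are regular for $m\ge2k$ and for $m\ge k$ respectively. ∎

Let $\mathcal D(c,c')$ be the space of *differential* operators $P$ over $B((t))$ for which $\widetilde P$ is regular. Call a monomial $t^i\tau^l\eta^\nu$ *allowed* if $i+l\in N(c,c')$.

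**Lemma 5.** *The degree $j$ components of the elements of $\mathcal D(c,c')$ of order at most $j$ are exactly the elements of $B[[t]]\otimes\mathbb C[\xi]_j$ that involve only allowed monomials.*

*Proof.* The space $\mathcal D(c,c')$ is stable under left and right multiplication by $B[[t^2]]$ and by the $\partial_{y_i}$. It is also stable under $P\mapsto\ell_cP-P\ell_{c'}$, which acts on principal symbols as $2\tau\partial_t$.

If $i+l\in N(c,c')$, apply the last operation $l$ times to $t^{i+l}$. The result has symbol a nonzero multiple of $t^i\tau^l$. Every symbol described in the lemma is a finite $B[[t^2]]$-linear combination of allowed monomials, so every such symbol occurs.

Conversely, let $P=\sum_\nu P_\nu\,\partial_y^\nu\in\mathcal D(c,c')$ have order at most $j$, where $P_\nu\in B((t))[\partial_t]$. Each $P_\nu$ lies in $\mathcal D(c,c')$, because $U_c$ and $U_{c'}$ do not involve $y$ or $\eta$. Put $l=j-|\nu|$, and let $f$ be the coefficient of $\partial_t^l$ in $P_\nu$. Then $f$ is regular. Taking the commutator of $P_\nu$ with $t^2$ a total of $l$ times gives a nonzero constant times $t^lf$. So all exponents of $t^lf$ lie in $N(c,c')$. ∎

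## 3. A global formal wave operator

In §§3–4 we assume that every $H\in\mathcal H$ satisfies (M) or (Q).

The group $W$ is generated by a finite set of involutions that is stable under conjugation by $W$. If a word in these generators contains a letter $s$ twice, it can be shortened, since $s\,s_1\cdots s_r\,s=(ss_1s)\cdots(ss_rs)$. Hence $W$ is finite (Dietzmann's argument).

### 3.1. A compactification

Enlarge $\Lambda_\alpha$ to the group of all translations preserving the poles of $u_\alpha$ together with their coefficients. This is an extension of finite index. It changes (1) only by an additive constant, and only in the elliptic case.

Regard $G_\alpha=\mathbb C/\Lambda_\alpha$ as the additive group, the multiplicative group or an elliptic curve. Let $C_\alpha$ be its smooth completion. Then $u_\alpha$ is a rational function on $C_\alpha$ that vanishes on $C_\alpha\setminus G_\alpha$.

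Let $\iota:V\to\prod G_\alpha$ be the map $x\mapsto((\alpha,x))_\alpha$, and let $G$ be the Zariski closure of its image. It is a vector group, a torus or an abelian variety. Let $X$ be the functorial resolution of the closure of $G$ in $\prod C_\alpha$. This is a smooth projective variety containing $G$ as a dense open subset. The action of $G$ on the closure, and every automorphism of the closure, lift to $X$ [Ko, Theorem 3.36 and Proposition 3.9.1].

Each $\xi\in V$ defines a holomorphic vector field $\partial_\xi$ on $X$. The projection $\pi_\alpha:X\to C_\alpha$ maps it to $(\alpha,\xi)\,d/dz$. So the fibres of $\pi_\alpha$ over $G_\alpha$ are smooth. The field $\partial_\xi$ is tangent to them if $(\alpha,\xi)=0$, and everywhere transverse to them otherwise.

Let $Z_\alpha\subset X$ be the preimage of the poles of $u_\alpha$, and put $Z=\bigcup Z_\alpha$. By transversality, each irreducible component $Y$ of $Z$ lies in exactly one $Z_\alpha$ and meets $G$. Define
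$$\mathcal R=\mathcal O(X\setminus Z).$$
Through $\iota$, this is a subalgebra of $F$ that contains $u$ and is stable under differentiation.

An affine isometry preserving $u$ permutes $\mathcal H$ and preserves the $c_H$. It therefore induces an automorphism of $\prod C_\alpha$ compatible with $\iota$, and so preserves $\mathcal R$. If it is a translation, it acts trivially on $\mathcal R$, by our choice of the $\Lambda_\alpha$. Thus the group generated by the non-integral reflections $s_H$ acts on $\Psi(\mathcal R)$ through $W$.

Let $Y\subset Z_\alpha$ be a component. The flow of $\partial_\alpha$ identifies a neighbourhood of $Y$ with the product of a $t$-disc and $Y$. Laurent expansion gives a homomorphism $\mathcal R\to B_Y((t))$ compatible with the derivations, where
$$B_Y=\mathcal O\Big(Y\setminus\bigcup_{\beta\ne\alpha}Z_\beta\Big).$$
Say that $H\in\mathcal H$ *lies over* $Y$ if $\iota(H)\subset Y$. In that case the expansion along $H$ is the pull-back of the expansion along $Y$. All $H$ over $Y$ have the same coefficient, which we call $c_Y$.

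**Lemma 6.** *The union of the $\iota(H)$, for $H$ lying over $Y$, is Zariski dense in $Y$.*

*Proof.* Let $G_0$ be the identity component of the kernel of $\pi_\alpha|_G$. Then $Y\cap G$ is a coset of $G_0$. The map from $V$ to the one-dimensional group $G/G_0$ is surjective; let $V_0$ be its kernel. The union of the hyperplanes over $Y$ is $\iota^{-1}(Y)$, which is a coset of $V_0$.

Let $G_1\subset G_0$ be the Zariski closure of $\iota(V_0)$. Then $\iota$ induces a holomorphic homomorphism $G/G_0\cong V/V_0\to G/G_1$ with Zariski dense image. The two groups are both vector groups, both tori or both abelian varieties, so this homomorphism is algebraic. Hence $\dim G/G_1\le1$, and $G_1=G_0$. ∎

By Lemma 6, a Laurent coefficient that vanishes on all $H$ over $Y$ vanishes on $Y$. Conditions (M) and (Q), together with Lemma 4, now give along every $Y$
$$U_{c_Y}^{-1}LU_{c_Y}=\Delta-\widetilde v,\qquad\widetilde v\text{ regular of order at most }0.\tag{4}$$
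The same holds for $L_W$, with $c_Y$ replaced by $0$ when $Y$ is integral. Indeed, the potential of $L_W$ lies in $\mathcal R$ and is invariant under every non-integral $s_H$.

**Lemma 7.**

(i) *An element of $\mathcal R$ that is regular along every $Y$ is constant.*

(ii) *If $a\in\mathcal R\otimes K$ and $Da=0$, then $a\in K$.*

(iii) *If $b\in B_Y[t]\otimes\mathbb C[\xi]$ and $Db=0$, then $b\in\mathbb C[\xi]$.*

*Proof.* Part (i) holds because $X$ is smooth and compact. Part (ii) follows from (i) and (2).

For (iii), fix a generic $\xi$ and view $b$ as a rational function on $\mathbb C\times Y$. It is annihilated by the vector field $\tau\partial_t+D'$. This field is transverse to each possible polar divisor $\mathbb C\times(Y\cap Z_\beta)$, so $b$ has no poles. Since $Y$ is compact, $b$ is constant along $Y$. Then $\tau\partial_tb=0$. ∎

### 3.2. Integration

In the rational and trigonometric cases, fix a $G$-fixed point $x_\infty\in X$; one exists by Borel's theorem. It lies outside $Z$. All the fields $\partial_\xi$ vanish there, and so do the potentials of $L$ and $L_W$.

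**Lemma 8.** *Let $f\in\mathcal R\otimes K_j$. Suppose that for every $Y$ there is $h_Y\in B_Y((t))\otimes K$ with $f-Dh_Y$ regular. Then $f=Dg$ for some $g\in F\otimes K_{j-1}$ all of whose first $x$-derivatives lie in $\mathcal R\otimes K_{j-1}$.*

*In the rational and trigonometric cases, if $f$ vanishes at $x_\infty$, one can take $g\in\mathcal R\otimes K_{j-1}$.*

*Proof.* Replace each $h_Y$ by its principal part, which is a finite sum. Let $\mathcal R_d=H^0(X,\mathcal O(dZ))$, a finite-dimensional space, and choose $d$ with $f\in\mathcal R_d\otimes K_j$. We first solve $\partial_\xi g=f$ for a fixed generic $\xi$.

*Local primitives.* Near $p\in Z$ choose coordinates $(s,w)$ centred at $p$ with $\partial_\xi=\partial/\partial s$. In a polydisc $|s|<2\varepsilon$, $|w|<\varepsilon'$, the divisor $Z$ is a finite union of graphs $s=s_i(w)$ with $|s_i|<\varepsilon$.

When the $s_i(w)$ are distinct, the form $f\,ds$ has no residues, because of the $h_Y$. By continuity its periods vanish for all $w$. So $g_p=\int_\varepsilon^sf\,ds$ is single-valued and holomorphic off $Z$. The function $g_p\prod_i(s-s_i)^d$ is holomorphic outside a set of codimension two, hence everywhere. Thus $g_p$ is meromorphic. Near $p\notin Z$ put $g_p=0$. In both cases $f-\partial_\xi g_p$ is holomorphic.

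*Gluing.* On overlaps $\partial_\xi(g_p-g_{p'})$ is holomorphic. By transversality, so is $g_p-g_{p'}$. These differences define a class in $H^1(X,\mathcal O)$.

By Hodge theory, $H^1(X,\mathbb C)\to H^1(X,\mathcal O)$ is surjective. After refining the cover and changing the $g_p$ by holomorphic functions, we may therefore assume that the differences are locally constant. The functions $\partial_ig_p$ then glue to elements of $\mathcal R_{d+1}$. Also $f-\partial_\xi g_p$ is a global holomorphic function, hence a constant.

Since $V$ is simply connected, the pull-backs of the $g_p$ glue, up to constants, to some $g\in F$. Adding a linear function gives $\partial_\xi g=f$. This $g$ lies in the finite-dimensional space
$$\mathcal P=\{g\in F:\ \partial_ig\in\mathcal R_{d+1}\text{ for all }i\}.$$

In the rational and trigonometric cases $X$ is a rational variety, so $H^1(X,\mathcal O)=0$. The $g_p$ can then be glued to an element of $\mathcal R_d$. If $f$ vanishes at $x_\infty$, evaluation there shows that the constant is zero. In this situation take $\mathcal P=\mathcal R_d$.

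*Dependence on $\xi$.* The map $\partial_\xi:\mathcal P\to\mathcal R_{d+1}$ is a matrix of linear forms in $\xi$. The linear system $\partial_\xi g=f$ is solvable for generic $\xi$, hence over $K$. Cramer's rule gives a solution homogeneous of degree $j-1$. ∎

**Proposition 9.** *There is $\Phi=1+(\text{negative order terms})\in\Psi(F)$ with $L\Phi=\Phi\Delta$, such that $\Phi q\Phi^{-1}\in\Psi(\mathcal R)$ for every constant-coefficient series $q$.*

*In the rational and trigonometric cases one can take $\Phi\in\Psi(\mathcal R)$, and the same holds for $L_W$.*

*Proof.* We seek $\Phi=e^\phi$ (pointwise exponential), where $\phi=\sum_{i\ge1}\phi_i$, the term $\phi_i$ lies in $F\otimes K_{-i}$, and its first $x$-derivatives lie in $\mathcal R\otimes K_{-i}$. We have
$$L\circ e^\phi-e^\phi\circ\Delta=\Big(2D\phi+\Delta_x\phi+\sum_i(\partial_i\phi)^2-u\Big)e^\phi .$$
Suppose that for $\phi=\phi_1+\dots+\phi_r$, with $r\ge0$, the bracket has order at most $-r$. Let $f\in\mathcal R\otimes K_{-r}$ be its component of degree $-r$.

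Fix $Y$. The $\phi_i$ are given on $V$, so we first choose expansions for them along $Y$. By construction in Lemma 8, each $\phi_i$ may be taken to be a $K$-linear combination of linear functions and of pulled-back primitives of locally exact meromorphic $1$-forms on $X$. To avoid choosing branches on $X$, we work along a hyperplane $H$ over $Y$, with $B$ the field $F_H$ of meromorphic functions on $H$, and then pass to $Y$.

Put $T=U_{c_Y}^{-1}\circ e^\phi\in\Psi(F_H((t)))$. By (4),
$$(\Delta-\widetilde v)\circ T-T\circ\Delta=f+(\text{terms of degree}<-r).$$
By Lemma 3, $f-2DT_{-r-1}$ is regular along $H$.

For $h=\sum h_it^i\in B((t))\otimes K$ define
$$\rho(h)=\sum_{i\ge0}\frac1{i!}\,(\tau^{-1}D')^i\,h_{-1-i}\ \in B\otimes K.\tag{5}$$
The map $\rho$ kills regular elements. It also kills the image of $D$, since the sum then telescopes. By removing poles from the top down, any $h$ is congruent to $\rho(h)\,t^{-1}$ modulo regular elements and the image of $D$.

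Thus $\rho(f)\in B_Y\otimes K$ vanishes on every $H$ over $Y$. By Lemma 6 it is zero, so $f$ satisfies the hypothesis of Lemma 8. Write $f=Dg$ as in that lemma and put $\phi_{r+1}=-g/2$. This completes the induction.

In the rational and trigonometric cases we have inductively $\phi_i\in\mathcal R\otimes K$, because then $f$ vanishes at $x_\infty$. The argument applies equally to $L_W$.

Finally, $A=\Phi q\Phi^{-1}$ satisfies $A\circ\Phi=\Phi\circ q$, that is,
$$\sum_\nu\frac1{\nu!}\,\partial_\xi^\nu A\cdot\big(e^{-\phi}\partial_x^\nu e^\phi\big)=q .$$
The factors in parentheses have coefficients in $\mathcal R$. This equation determines the components of $A$ recursively, so $A\in\Psi(\mathcal R)$. ∎

## 4. From formal to differential operators

Let $L'$ be either $L$ or, in the rational and trigonometric cases, $L_W$. Let $\Phi'$ be its wave operator and $c'_Y$ its coefficient along $Y$. Put $N_Y=N(c_Y,c'_Y)$, and let $\mathcal D_Y$ be the space $\mathcal D(c_Y,c'_Y)$ over $B_Y$.

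By Lemma 4, $N_Y=2\mathbb Z_{\ge0}$ if $Y$ is non-integral. If $Y$ is integral with $c_Y=k_Y(k_Y+1)$, then $N_Y$ omits at most $k_Y$ non-negative integers.

Define
$$\mathcal I=\{A\in\Psi(\mathcal R):\ LA=AL'\}.$$
The principal symbol of $A\in\mathcal I$ is killed by $D$, so it lies in $K$ by Lemma 7(ii). Proposition 9 and successive subtraction give
$$\mathcal I=\{\Phi\,q\,\Phi'^{-1}:\ q\text{ a constant-coefficient series}\}.\tag{6}$$
By (4) and Lemma 3,
$$\widetilde A=U_{c_Y}^{-1}AU_{c'_Y}\text{ is regular, for all }A\in\mathcal I\text{ and all }Y.\tag{7}$$

**Proposition 10.** *The differential operators of order at most $m$ in $\mathcal I$ form a space of dimension at least*
$$\dim\mathbb C[\xi]^W_{\le m}-\binom{m+n-1}{n-1}\sum_{Y\text{ integral}}k_Y .$$

*Proof.* Let $I_j$ be the space of $W$-invariant elements of $\mathcal I$ of order at most $j$. By (6) and averaging, $I_j/I_{j-1}\cong K_j^W$. For $-1\le j\le m$ put
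$$E_j=\{A\in I_m:\ \text{for every }Y\text{ there is }P_Y\in\mathcal D_Y\text{ with }\operatorname{ord}(A-P_Y)\le j\}.$$
Then $E_j\supset I_j$, and $E_m=I_m$. Let $E'_j$ consist of those $A\in E_j$ whose component $a_j$ is polynomial in $\xi$.

For $A\in E_j$, let $b_Y$ be the degree $j$ component of $A-P_Y$. It equals the degree $j$ component of $\widetilde A-\widetilde P_Y$, so it is regular by (7).

*Step 1: removing denominators.* Along $Y$, the symbols $a_j$ and $b_Y$ differ by a polynomial in $\xi$. So the class of $a_j$ in $\mathcal R\otimes(K_j/\mathbb C[\xi]_j)$ is regular along every $Y$. By Lemma 7(i) this class is constant in $x$. It is $W$-invariant, so it can be cancelled by an element of $I_j$.

Thus $E_j=E'_j+I_j$. Also $(E'_j\cap I_j)/I_{j-1}\cong\mathbb C[\xi]^W_j$. Hence
$$\dim E'_j/I_{j-1}=\dim E_j/I_j+\dim\mathbb C[\xi]_j^W .\tag{8}$$

*Step 2: the obstruction.* Let $j\ge0$ and $A\in E'_j$. Then $b_Y\in B_Y[[t]]\otimes\mathbb C[\xi]_j$. Let $\bar b_Y$ be the part of $b_Y$ consisting of monomials that are not allowed. By Lemma 5, $\bar b_Y$ does not depend on the choice of $P_Y$, and $E_{j-1}$ is the kernel of the linear map $A\mapsto(\bar b_Y)_Y$ on $E'_j$.

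Suppose $Y$ is non-integral. By $W$-invariance and Lemma 6, the expansion of $A$ along $Y$ is invariant under $(t,\tau)\mapsto(-t,-\tau)$. This involution fixes $U_{c_Y}$, so it preserves $\mathcal D_Y$. Averaging $P_Y$, we may assume that $b_Y$ is invariant. Then $\bar b_Y=0$.

Suppose $Y$ is integral. Then $\bar b_Y$ is polynomial in $t$. By (4), the operator $LP_Y-P_YL'$ lies in $\mathcal D_Y$. Since $LA=AL'$, this operator has order at most $j+1$, and its component of degree $j+1$ is $-2Db_Y$. By Lemma 5, $Db_Y$ involves only allowed monomials.

The operator $D$ preserves the total degree in $(t,\tau)$, so $D\bar b_Y=0$. By Lemma 7(iii), $\bar b_Y$ has constant coefficients. It therefore lies in the span of the degree $j$ monomials $\tau^l\eta^\nu$ with $l\notin N_Y$.

*Step 3: counting.* Over all degrees $0\le j\le m$, there are at most $k_Y\binom{m+n-1}{n-1}$ such monomials. Apply (8) and Step 2 for $j=m,\dots,0$. This shows that $\dim E_{-1}/I_{-1}$ is at least the number in the proposition.

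By Step 1, every class in $E_{-1}/I_{-1}$ has a representative $A$ with $a_{-1}=0$. Then $A_+=\sum_{i\ge0}a_i$ is a differential operator, and $A-A_+$ has order at most $-2$. So $LA_+-A_+L'$ is a differential operator of order at most $-1$, and hence zero. Distinct classes give distinct operators $A_+\in\mathcal I$. ∎

### Proof of Theorem 2

Recall that $\dim\mathbb C[\xi]^W_{\le m}=m^n/(n!\,|W|)+O(m^{n-1})$. Part 4 is then Proposition 10 with $L'=L_W$ and $m$ large.

Now take $L'=L$, and let $\mathcal C$ be the centraliser of $L$ in $\mathcal R[\partial]$. By (6), it is commutative and has constant principal symbols. By (7), it is contained in every $\mathcal D_Y$. By Lemma 5, its symbols are even in $\tau$ at each non-integral $Y$, so they are $W$-invariant. Together with §3.1, this proves part 1 and the upper bound in part 2. Proposition 10 gives the lower bound.

*Complete integrability.* The algebra $\operatorname{gr}\mathcal C\subset\mathbb C[\xi]$ spanned by the principal symbols has transcendence degree $n$. Otherwise some $\xi_i$ would be transcendental over it. The spaces $\xi_i^l\,(\operatorname{gr}\mathcal C)_{\le m}$, $0\le l\le m$, would then form a direct sum inside $\mathbb C[\xi]_{\le2m}$. By part 2 this is impossible for large $m$.

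So we can choose $L_1=L,L_2,\dots,L_n\in\mathcal C$ with algebraically independent symbols $p_1,\dots,p_n$.

*Maximality.* Let $A\in\Psi(F)$ commute with $\mathcal C$, and let $a$ be its principal symbol. Then $\sum_j\partial_{\xi_j}p_i\,\partial_{x_j}a=0$ for all $i$. The Jacobian of the $p_i$ is nonzero, so $a\in K$. Subtract $\Phi a\Phi^{-1}$ and repeat. This shows $A\in\mathcal I$. If $A$ is differential, then $A\in\mathcal C$.

*Rank.* Let $F\otimes\mathcal C$ act on $F[\partial]$ by $(f\otimes A)\cdot P=fPA$. Choose a basis of $\mathcal C$ with linearly independent principal symbols. In this basis we see that a nonzero element of $F\otimes\mathcal C$ multiplies principal symbols by a nonzero element of $F\otimes\mathbb C[\xi]^W$. So $F\otimes\mathcal C$ is a domain and $F[\partial]$ is torsion-free over it.

By Chevalley's theorem, $\mathbb C[\xi]$ has a homogeneous basis $e_1=1,e_2,\dots,e_{|W|}$ over $\mathbb C[\xi]^W$. Comparing symbols, the operators $e_j(\partial)$ are independent over $F\otimes\mathcal C$.

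No $|W|+1$ operators are independent. If they were, and had orders at most $m_0$, we would have $(|W|+1)\dim\mathcal C_{\le m}\le\binom{m+m_0+n}{n}$ for all $m$. This contradicts part 2.

Hence there are $h\ne0$ and $h_{ijl}$ in $F\otimes\mathcal C$ with
$$h\cdot(\partial_ie_j)=\sum_lh_{ijl}\cdot e_l\qquad\text{for all }i,j.$$
Let $\mathcal C'\subset\mathcal C$ be any finitely generated subalgebra that contains $L_1,\dots,L_n$ and over which $h$ and the $h_{ijl}$ are defined.

By the Leibniz rule, the span of the $e_j$ over $(F\otimes\mathcal C')[h^{-1}]$ is stable under left multiplication by the $\partial_i$. It contains $1$, so it is all of $F[\partial][h^{-1}]$. Thus this module is free of rank $|W|$. For every character $\lambda$ of $\mathcal C'$ with $(1\otimes\lambda)(h)\ne0$, we obtain
$$\dim_F\ F[\partial]\Big/\sum_{A\in\mathcal C'}F[\partial]\,(A-\lambda(A))=|W| .$$
This is part 3. ∎

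## 5. Necessity

In this section we assume only condition (b) of Theorem 1.

**Lemma 11.** *For each $\beta\in V\setminus\{0\}$ there is $P\in\Psi(F)$ that commutes with $L$ and has principal symbol $q=(\beta,\xi)$.*

*Proof.* Let $p_1,\dots,p_n$ be the symbols in (b). Choose a nonzero polynomial $f(T)=\sum f_iT^i$ over $\mathbb C[p_1,\dots,p_n]$, of least degree, with $f(q)=0$. We may assume that $f_i$ is homogeneous of degree $d-i$ in $\xi$, for some $d$. By minimality, $f'(q)\ne0$. Choose operators $A_i$ of order at most $d-i$, commuting with $L$, whose components of degree $d-i$ are the $f_i$.

Adding to $P$ a term $b$ of degree less than $1$ changes $\sum A_iP^i$ by $f'(q)\,b$ plus lower terms. So the equation $\sum A_iP^i=0$ can be solved degree by degree, starting from $q$.

If $[L,P]$ were nonzero, with principal symbol $\sigma$, then $0=[L,\sum A_iP^i]$ would have the nonzero leading component $f'(q)\,\sigma$. Hence $[L,P]=0$. ∎

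**Lemma 12.** *If $a\in F\otimes K$ and $Da\in\mathbb C[x]\otimes K$, then $a\in\mathbb C[x]\otimes K$.*

*Proof.* Differentiating in $x$ and clearing denominators, we may assume that $Da=0$ and that $a$ is a polynomial in $\xi$ of degree less than $d$. From $[\partial_{\xi_i},D]=\partial_{x_i}$ we get
$$0=D^d\partial_{\xi_i}^da=(-1)^dd!\,\partial_{x_i}^da$$
for every $i$. ∎

**Proposition 13.** *If (b) holds and $H$ satisfies neither (M) nor (Q), then $H$ satisfies (S).*

*Proof.* We may assume $n\ge2$. Let $\alpha$ be the normal of $H$. We use §2 with $c=c'=c_H$ and $B=F_H$, the field of meromorphic functions on $H$.

By Lemma 4 there is a least $m\notin N(c,c)$ with $w:=v_m\ne0$. This $m$ is odd, and $\kappa:=\kappa_{m+1}(m)\ne0$. Write $\widetilde v=\sum_{i\ge0}\omega_i$ with $\omega_i$ of degree $-i$. By (3):

- $\omega_i\in\tau^{-i}F_H((t))$ for all $i$;
- $\omega_i$ is regular for $i\le m$;
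- for $i=m+1$ and $i=m+2$, the principal part of $\omega_i$ is $\kappa_i(m)\,w\,t^{m-i}\tau^{-i}$.

Take $0\ne\beta\perp\alpha$, and let $P=q+r_0+r_1+\cdots$ be as in Lemma 11, with $r_i$ of degree $-i$. The components of degree $1$ and $0$ of $[L,P]=0$ are
$$Dr_0=0,\qquad2Dr_1+\Delta_xr_0+\partial_\beta u=0 .$$
Put
$$g=-\sum_{\gamma\in\mathcal A\setminus\{\alpha\}}\frac{(\gamma,\beta)}{2(\gamma,\xi)}\,u_\gamma\big((\gamma,x)\big).$$
Then $g$ is regular along $H$, and $2Dg=-\partial_\beta u$. By Lemma 12, both $r_0$ and $r_1-g$ lie in $\mathbb C[x]\otimes K$.

The series $U_c$ commutes with $q$, and $U_c-1$ has negative order. Hence $\widetilde P=q+\sum_{i\ge0}\tilde r_i$ with $\tilde r_0=r_0$ and $\tilde r_1=r_1$. The component of degree $-i$ of $[\Delta-\widetilde v,\widetilde P]=0$ is
$$2D\tilde r_{i+1}=-\Delta_x\tilde r_i-\partial_\beta\omega_i+\sum_{a+b<i}[\omega_a,\tilde r_b]_{-i}.\tag{9}$$
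By (2) and induction, $\tilde r_0,\dots,\tilde r_{m+1}$ are regular. We examine the next three equations.

*The equation $i=m+1$.* The right side of (9) has principal part $-\kappa\,(\partial_\beta w)\,t^{-1}\tau^{-m-1}$. By (2), $\tilde r_{m+2}$ is regular and $\partial_\beta w=0$. Since $\beta\perp\alpha$ was arbitrary, $w$ is a nonzero constant.

*The equation $i=m+2$.* Now $\partial_\beta\omega_{m+2}$ is regular. The principal part of the right side comes only from $[\kappa wt^{-1}\tau^{-m-1},r_0]$, so its coefficients lie in $\mathbb C[y]\otimes K$. Solving from the highest pole downwards, the same is true of the principal part of $\tilde r_{m+3}$.

*The equation $i=m+3$.* Put
$$\mathcal N=\mathbb C[y]\otimes K+F_H\otimes\mathbb C[\tau^{\pm1},\eta].$$
This space is stable under $D'$ and under multiplication by $\tau^{\pm1}$.

Every $\tilde r_b$ in the sum in (9) is regular. So singular commutators occur only for $(a,b)=(m+1,0)$, $(m+2,0)$ and $(m+1,1)$. Write $\tilde r_1=g+(r_1-g)$. Every term on the right of (9) then has a principal part with coefficients in $\mathcal N$, with one possible exception. The exception is $\kappa w$ times the leading component of $[t^{-1}\tau^{-m-1},g]$, namely
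$$\Theta=-(m+1)\,t^{-1}\tau^{-m-2}\,\partial_tg+t^{-2}\tau^{-m-1}\,\partial_\tau g .$$
Apply the map $\rho$ of (5), which kills the left side of (9). We get $\rho(\Theta)\in\mathcal N$.

For regular $h$ we have $\rho(t^{-2}h)=\tau^{-1}(Dh)|_{t=0}$. Since $Dg$ does not depend on $\xi$, we also have $D\partial_\tau g=-\partial_tg$. Therefore
$$\rho(\Theta)=-(m+2)\,\tau^{-m-2}\,\partial_tg|_{t=0}.$$
It follows that
$$\sum_{\gamma\ne\alpha}\frac{(\gamma,\beta)(\gamma,\alpha)}{(\gamma,\xi)}\,u'_\gamma\big((\gamma,x)\big)\Big|_H\ \in\ \mathcal N .$$

The functions $1/(\gamma,\xi)$, $\gamma\ne\alpha$, are linearly independent modulo $\mathbb C[\tau^{\pm1},\eta]$. Each $u'_\gamma|_H$ has poles, so it is nonzero modulo $\mathbb C[y]$. Hence $(\gamma,\beta)(\gamma,\alpha)=0$ for all $\gamma\ne\alpha$ and all $\beta\perp\alpha$.

Since $\gamma$ is not proportional to $\alpha$, we can choose $\beta\perp\alpha$ with $(\gamma,\beta)\ne0$. So $(\gamma,\alpha)=0$, which is (S). ∎

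## 6. Proofs of Theorem 1 and the corollaries

**Theorem 1.** The implication (a)⇒(b) is trivial, and (b)⇒(c) is Proposition 13.

Assume (c). If no hyperplane satisfies (S), complete integrability was shown in the proof of Theorem 2. Otherwise $L$ is the sum of a one-variable operator and an operator on $\alpha^\perp$. The latter is either a Laplacian or an operator of the form (1) satisfying (c). Conclude by induction on $n$. ∎

**Corollary A.** Here each $u_\alpha$ is a multiple of $z^{-2}$, so (S) implies (M). By Theorem 1, $L$ is completely integrable exactly when every $H$ satisfies (M) or (Q). This holds for every generalised locus configuration.

Conversely, suppose it holds. Then $W$ is a finite group generated by orthogonal reflections, hence a Coxeter group, and it preserves $u$. Every reflection in $W$ is conjugate to one of the generating reflections. So the mirrors of $W$ are exactly the non-integral hyperplanes, and all other hyperplanes satisfy (Q). This is [BC, Definition 3.1]. ∎

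**Corollary B.** The potentials of [CEO, §2] are sums $\sum c_a\wp(a(x))$ over affine functions $a$ whose gradients generate a lattice. Proportional gradients are commensurable, so these potentials have the form (1) up to a constant. All hyperplanes satisfy (Q), so $W$ is trivial.

Take $\mathcal C'$ as in the proof of Theorem 2(3). It is a finitely generated commutative domain containing $L_1=L,L_2,\dots,L_n$. By part 2 it has Krull dimension $n$. By part 1 its coefficients are rational functions on the abelian variety. By part 3 it has rank one. This is the definition of algebraic integrability in [BEG, §2.4] and [CEO, §3]. ∎

**Corollary C.** These potentials have the form $\sum_{\beta\in R_+}c_\beta\,\wp_\Lambda(\beta(x))$, where $R=R_+\cup-R_+$ is a finite set of linear forms and $c_{-\beta}=c_\beta$. We use two observations.

First, suppose that $s_\beta$ preserves $R$ and $c$, and that $s_\beta\gamma-\gamma\in\mathbb Z\beta$ for all $\gamma\in R$. Then all hyperplanes $\beta(x)\in\Lambda$ satisfy (M).

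Second, suppose that $c_\alpha=2(\alpha,\alpha)$ and that $\pm\alpha$ are the only multiples of $\alpha$ in $R$. On the hyperplanes $\alpha(x)\in\Lambda$, condition (Q) reads
$$\sum_{\beta\in R\setminus\{\pm\alpha\}}c_\beta\,(\alpha,\beta)\,\wp'_\Lambda(\beta(x))=0 .$$
It holds for every $\Lambda$ provided that
$$\sum_{\beta\in\Gamma}c_\beta\,(\alpha,\beta)=0\quad\text{for each class }\Gamma\text{ of }R\setminus\{\pm\alpha\}\text{ modulo }\mathbb Z\alpha.\tag{10}$$

For the Sergeev–Veselov systems, the first observation applies to the real roots, by the axioms in [SV, §2]. The imaginary roots have $c_\alpha=2(\alpha,\alpha)$ and satisfy (Q) in the trigonometric case [SV, end of §2].

This trigonometric identity implies (10). Indeed, expansion in exponentials shows that the trigonometric functions $\wp'_\Lambda\circ\beta$ on $\ker\alpha$ are linearly independent when the restrictions of the $\beta$ are distinct up to sign. Each imaginary root $\alpha$ in the list of [SV] is primitive in $\mathbb ZR$, so roots with equal restrictions are congruent modulo $\mathbb Z\alpha$. Hence Theorem 1 applies for every $\Lambda$.

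The Gaiotto–Rapčák operator [GR], with a general $\wp_\Lambda$, is
$$\sum_ie_i\,\partial_{z_i}^2-\sum_{i<j}c_{ij}\,\wp_\Lambda(z_i-z_j),\qquad c_{ij}=-\frac{2\epsilon_1\epsilon_2\epsilon_3}{e_ie_j}.$$
Here the $\epsilon_a$ are nonzero, $\epsilon_1+\epsilon_2+\epsilon_3=0$, and $e_i=\epsilon_a$ when particle $i$ has species $a$.

If $i$ and $j$ have the same species, the first observation applies. Otherwise $\alpha=z_i-z_j$ has $c_{ij}=2(e_i+e_j)=2(\alpha,\alpha)$, and (10) is the identity $c_{il}e_i-c_{jl}e_j=0$. Again Theorem 1 applies. ∎
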